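\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage{fullpage}
\usepackage{hyperref}

\DeclareMathOperator{\Whit}{Whit}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\modu}{\text{-mod}}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\sA}{\EuScript A}
\newcommand{\sC}{\EuScript C}
\newcommand{\sE}{\EuScript E}
\newcommand{\sK}{\EuScript K}
\newcommand{\sN}{\EuScript N}
\newcommand{\fL}{\mathfrak L}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fu}{\mathfrak u}
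\newcommand{\fv}{\mathfrak v}
\newcommand{\fz}{\mathfrak z}
\newcommand{\ty}{\mathsf t}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Whittaker genericity for loop group actions at irrational level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that at irrational level every nonzero categorical representation of a loop group has a nonzero Whittaker model, as predicted by Gaitsgory's local quantum Langlands conjectures. We also find exactly the rational levels at which this remains true. The proof uses categorical Moy-Prasad theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}

In \cite{Gai}, Gaitsgory proposed a local version of the quantum geometric Langlands correspondence. Its first step, Conjecture 3.6 there, says that at irrational level the Whittaker model is an equivalence from categories acted on by $G((t))$ to factorization module categories over the Whittaker category of the affine Grassmannian. This predicts something quite unlike the classical theory: \emph{every} nonzero representation should be generic. At integral level that is false, as the trivial action on $\operatorname{Vect}$ shows. In this paper we prove the prediction, and we decide its validity at all other levels.

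For $G$ simple and adjoint, the answer is as follows. Let the level be $c$ times the basic form. Then $\Whit(\sC)=0$ implies $\sC=0$ for all $\sC$ if and only if $c$ is irrational, or $c$ is rational with denominator $q$ satisfying
\begin{equation}\label{e:threshold}
q\geq \mathsf h\ \text{ if }(q,\mathsf r)=1,\qquad q\geq \mathsf r\cdot{}^L\mathsf h^\vee\ \text{ if }\mathsf r\mid q.
\end{equation}
Here $\mathsf h$ is the Coxeter number, $\mathsf r$ is the lacing number, and ${}^L\mathsf h^\vee$ is the dual Coxeter number of the Langlands dual group. Theorem \ref{main} treats all reductive groups. No assumption of finiteness or of tame ramification is made on $\sC$.

It follows that at these levels every $G((t))$-category is generated by its Whittaker objects, and that several properties of equivariant functors can be tested on Whittaker models (Corollary \ref{consequences}). We do not prove the rest of Gaitsgory's conjecture. In particular, we do not show that $\Whit$ is fully faithful on the 2-category of representations, or that it detects arbitrary equivalences.

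The closest earlier results are generation theorems valid at every level. For $PGL_2$, Raskin \cite{RasGL2} showed that Whittaker objects suffice once one adds the invariants of the radical of an Iwahori subgroup. For general $G$, Yang \cite{Y1} and Raskin-Yang \cite{RY} obtained a similar statement with semistable Moy-Prasad invariants in place of Whittaker objects. On the factorization side, Chen-Fu-Gaitsgory-Yang \cite{CFGY} prove a full faithfulness theorem for the functor that precedes the passage to Whittaker models. We refer to \cite{DF} for genericity over finite dimensional groups, and to \cite{DLYZ} for twisted Hecke categories in depth zero.

The bound \eqref{e:threshold} is familiar in two other settings. It defines the nondegenerate admissible levels in the theory of W-algebras \cite{FKW, Ar}. Bounds of this kind also govern the genericity of representations of high degree covers of $p$-adic groups; see \cite{KP, GT, Kar}.

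\subsection{Methods}

We start from the idea by which \cite{RY} proves the Frenkel-Gaitsgory localization conjecture. One decomposes a category over the characters of a Moy-Prasad quotient, trades an unstable character for a smaller depth by moving in the building, and finishes in depth zero with Iwahori invariants.

For the categories studied in \cite{RY} the semistable part vanishes. Here it does not, so we repeat the procedure inside the centralizer of a semistable character until we reach depth zero for a twisted Levi subgroup. This is where the level enters. Translations in the building shift the Iwahori monodromy by the level, and a large denominator lets us make the monodromy non-integral on all coroots at a special point. That gives a Whittaker object for the twisted Levi subgroup. We then climb back to $G$ using Kostant slices.

Towers of twisted Levi subgroups and their Heisenberg groups come from the $p$-adic theory \cite{Yu, Kim}. A categorical theory of induction from twisted Levi subgroups, partly joint with Dhillon and Varshavsky, is announced in \cite{Y2}. We do not need it, because we only track whether categories vanish, and Kirillov's orbit method \cite{Kir} is enough for that (compare \cite{BD}). Moving in the building along an $\mathfrak{sl}_2$-triple is modelled on \cite{MW, BM}.

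\subsection{Notation and Background}\label{ss:notation}

The ground field $k$ is algebraically closed of characteristic $0$, and $F=k((t))$. The group $G$ is connected reductive, with Borel subgroup $B=TN$ and adjoint quotient $G_{\ad}$. We put $\fL=\fg((t))$, and $\langle X,Y\rangle$ denotes the constant term of the Killing pairing of $X,Y\in\fL$. The letter $\epsilon$ always denotes a sufficiently small positive rational number.

Categories are cocomplete DG categories, functors are continuous, and group actions are strong; see \cite{Ber, FG, RasW}. A \emph{level} is an invariant symmetric form $\kappa$ on $\fg$. A \emph{$G((t))$-category} is a module over $D_\kappa(G((t)))$, normalized so that $\widehat\fg_\kappa\modu$ is an example. The twisting is canonically trivial on prounipotent subgroups, compatibly with inclusion and conjugation.

Let $K$ be a connected group acting on $\sC$ and let $\psi$ be a character of its Lie algebra $\fk$. We write $\sC^{K,\psi}$ or $\sC^{\fk,\psi}$ for the invariants against the corresponding character sheaf $\delta_{K,\psi}$. They are nonzero exactly when convolution with $\delta_{K,\psi}$ is nonzero, and we then say that $(\fk,\psi)$ \emph{occurs} in $\sC$.

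Extension of scalars commutes with invariants and does not kill a nonzero category. When proving nonvanishing statements, we may therefore assume that $\sC$ is defined over a subfield $k_0$ over which $k$ has infinite transcendence degree. We do so. Each category that we build from $\sC$ is then defined over a subfield of finite transcendence degree over $k_0$. This convention is used only through Lemma \ref{fibers}.

\section{Moy-Prasad supports}\label{s:supports}

In this section and in Sections \ref{s:descent}--\ref{s:ascent}, $G$ is simple and simply connected, and $\sC$ is a $G((t))$-category.

\subsection{Gradings}

Each $x\in X_*(T)_\bQ$ defines a grading of $\fL$ in which $\fg_\alpha t^i$ has degree $\alpha(x)+i$. By a \emph{point} we mean a $G_{\ad}(k[t^{\pm1}])$-conjugate of such a grading. Every point is also $G(k[t^{\pm1}])$-conjugate to one in $X_*(T)_\bQ$.

For a closed graded subspace $\fv\subset\fL$, we write $\fv_x(d)$, $\fv_{x,\geq d}$ and $\fv_{x,>d}$ for its parts of the indicated degrees. Let $K_{x,0+}=\exp(\fL_{x,>0})$, and let $L_x$ be the connected reductive group with Lie algebra $\fL_x(0)$. Their product is the parahoric subgroup $P_x$.

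If $\mu$ is a rational cocharacter of $L_x$, then adding $\mu$-weights to degrees gives a new point $x+\mu$. For each $d$ we have $\fL_{x,>d}\subset\fL_{x+\epsilon\mu,>d}$. We also regard $\mu$ as an element of $\fL_x(0)$.

Fix an isomorphism $d\mapsto\zeta^d$ from $\bQ/\bZ$ to the roots of unity in $k$. A rational cocharacter $\mu$ then defines an element $\zeta^\mu$ of finite order. Put $\theta_x=\zeta^x$ for $x\in X_*(T)_\bQ$, and extend this to all points by conjugation. Evaluation at $t=1$, denoted $\ev$, identifies $\fL_x(d)$ with the $\zeta^d$-eigenspace of $\theta_x$ in $\fg$. We have $\theta_{x+\mu}=\zeta^\mu\theta_x$.

A homogeneous element is conjugate over $\overline F$ to a nonzero multiple of its evaluation. So the two are simultaneously semisimple, nilpotent or regular. The Jordan components of a homogeneous element are homogeneous of the same degree, and a homogeneous nilpotent element lies in a homogeneous $\mathfrak{sl}_2$-triple.

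\subsection{Supports}

We regard $\xi\in\fL$ as a functional on $\fL$. A subalgebra $\fk\subset\fL_{x,>0}$ is \emph{subordinate} to $\xi$ if it is isotropic for the form $\langle\xi,[-,-]\rangle$. It is a \emph{polarization} of $\xi$ if it is a maximal isotropic subspace of $\fL_{x,>0}$. Open polarizations exist, since $\xi$ factors through a finite dimensional nilpotent quotient.

\begin{definition}
The \emph{support} of $\sC$ at $x$ is the set $\Sigma_x$ of $\xi\in\fL$ such that $(\fk,\xi)$ occurs in $\sC$ for every open subalgebra $\fk\subset\fL_{x,>0}$ subordinate to $\xi$.
\end{definition}

\begin{proposition}\label{supports}
\begin{enumerate}
\item The set $\Sigma_x$ is stable under $P_x$ and under translation by $\fL_{x,\geq0}$. For $g\in G(k[t^{\pm1}])$ we have $g\Sigma_x=\Sigma_{gx}$.
\item If $\fk\subset\fL_{x,>0}$ is open and $(\fk,\psi)$ occurs, then $\psi$ is the restriction of an element of $\Sigma_x$. In particular, $\Sigma_x$ is nonempty if $\sC\neq0$.
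\item If $\fk$ is an open polarization of $\xi$ and $(\fk,\xi)$ occurs, then $\xi\in\Sigma_x$.
\item If $\fL_{x,>0}\subset\fL_{y,>0}$, then $\Sigma_x=\Sigma_y+\fL_{x,\geq0}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (1) holds because conjugation preserves occurrence and $\fL_{x,\geq0}=(\fL_{x,>0})^\perp$.

For (2), choose $d>0$ with $\fL_{x,>d}\subset\ker\psi$. Apply Lemma \ref{kirillov} to the action of $K_{x,0+}/\exp(\fL_{x,>d})$ on the invariants of $\exp(\fL_{x,>d})$. The resulting $\xi$ lies in $\Sigma_x$, since a subalgebra subordinate to $\xi$ remains so after adding $\fL_{x,>d}$. The last assertion follows because $\sC$ is generated by the invariants of congruence subgroups.

If $\fk$ is an open polarization of $\xi$, then $\exp(\fk)$ acts transitively on the functionals on $\fL_{x,>0}$ that agree with $\xi$ on $\fk$. Indeed, these form a finite dimensional affine space in which the orbit of $\xi$ is open by a dimension count and closed by unipotence. Now (3) follows from (1) and (2).

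In (4), the inclusion $\supset$ is clear. Given $\xi\in\Sigma_x$, choose an open polarization $\fk\subset\fL_{x,>0}$ and extend $\xi|_\fk$ to some $\xi'\in\Sigma_y$ by (2). After conjugating by $\exp(\fk)\subset P_y$, we can arrange that $\xi'$ and $\xi$ agree on $\fL_{x,>0}$.
\end{proof}

\subsection{Types}\label{ss:types}

A \emph{polar datum} at $x$ is a sequence $\gamma_1,\dots,\gamma_n$ of commuting nonzero semisimple elements $\gamma_i\in\fL_x(-r_i)$, where $r_1>\dots>r_n>0$. We allow $n=0$, with $r_0=\infty$. We write $\gamma$ both for the sequence and for its sum.

Let $\fm_i\subset\fL$ be the common centralizer of $\gamma_1,\dots,\gamma_i$, and put $\fm=\fm_n$ and $\fq_i=[\gamma_i,\fm_{i-1}]$. Then
\[
\fL=\fm\oplus\fq_1\oplus\dots\oplus\fq_n
\]
is an orthogonal decomposition into graded $\fm$-modules. On $\fq_i$, the operator $\ad\gamma_i$ is invertible and $\ad\gamma_j=0$ for $j<i$.

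Let $H_x\subset L_x$ be the connected subgroup with Lie algebra $\fm_x(0)$. Let $M\subset G$ be the common centralizer of the $\ev(\gamma_i)$, with Lie algebra $\overline\fm$. It is a $\theta_x$-stable Levi subgroup, and $\ev$ identifies $H_x$ with the identity component of $M^{\theta_x}$.

Given a maximal torus $S\subset H_x$, we call $\sA=x+X_*(S)_\bQ$ an \emph{apartment}. For every $y\in\sA$, $\gamma$ is a polar datum at $y$ with the same degrees, and $S$ is a maximal torus of $H_y$.

\begin{definition}
A \emph{type} is a quadruple $\ty=(x,\gamma,s,X)$, where $\gamma$ is a polar datum at $x$, $s$ is a rational number with $0<s\leq r_n$, and $X\in\fm_x(-s)$. It is \emph{strict} if $s<r_n$, and \emph{regular} if $X$ is regular in $\fm$. It \emph{occurs} in $\sC$ if $\Sigma_x$ meets $\gamma+X+\fm_{x,>-s}$.
\end{definition}

When $\fm$ is abelian, $0$ counts as a regular nilpotent element, with the zero triple as its principal $\mathfrak{sl}_2$-triple. All of our movements in positive depth rest on the next lemma.

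\begin{lemma}\label{step}
Suppose that a strict type $(x,\gamma,s,X)$ occurs. Let $\fc\subset\fm$ be a closed graded subspace with $\fm=[X,\fm]+\fc$, and let $\mu$ be a rational cocharacter of $H_x$. Then $\Sigma_{x+\epsilon\mu}$ meets $\gamma+X+\fc_{x,>-s}$.
\end{lemma}

\begin{proof}
Put $y=x+\epsilon\mu$ and take $\xi\in\Sigma_x\cap(\gamma+X+\fm_{x,>-s})$. By Proposition \ref{supports}, $\xi+Y\in\Sigma_y$ for some $Y\in\fL_{x,\geq0}$, and $\Sigma_y$ is stable under $K_{x,0+}$. We conjugate by this group in two stages. All degrees are taken at $x$.

Suppose that $Y\in\fm+\fL_{x,\geq d}$ with $d\geq0$, and let $Y_i$ be its component in $\fq_{i,x}(d)$. Choose $Z_i\in\fq_{i,x}(d+r_i)$ with $[\gamma_i,Z_i]=Y_i$. Since $s<r_n$, the leading term of $\ad\xi$ on $\fq_i$ is $\ad\gamma_i$. So conjugation by $\exp(\sum Z_i)$ subtracts $\sum Y_i$ from $\xi+Y$, modulo degrees greater than $d$. These corrections converge as $d$ increases, and in the limit $Y\in\fm_{x,\geq0}$.

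Our element now has the form $\gamma+X+Y'$ with $Y'\in\fm_{x,>-s}$. Suppose that $Y'\in\fc+\fm_{x,\geq d}$ with $d>-s$. Its component of degree $d$ is congruent modulo $\fc$ to $[X,Z]$ for some $Z\in\fm_x(d+s)$. Conjugation by $\exp(Z)$ fixes $\gamma$ and subtracts $[X,Z]$, modulo degrees greater than $d$. In the limit $Y'\in\fc$.
\end{proof}

\section{Whittaker categories}

In this section $G$ is any connected reductive group.

\subsection{The Whittaker model}

Let $f_\circ$ be the sum of the negative Chevalley generators, and put $\psi_0=\langle tf_\circ,-\rangle$. A \emph{Whittaker character} of $\fn((t))$ is a $T_{\ad}(F)$-translate $\psi$ of $\psi_0$. We set $\Whit_\psi(\sC)=\sC^{N((t)),\psi}$, a full subcategory of $\sC$.

Up to $T(F)$-conjugacy there are finitely many Whittaker characters, and this set does not change when $k$ is enlarged. There is only one if the center of $G$ is connected.

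For $n\geq1$, let $I_n$ be the prounipotent group with Lie algebra
\[
\mathfrak i_n=\Ad_{t^{-n\check\rho}}\bigl(\fn[[t]]+t^n\fg[[t]]\bigr).
\]
The functional $\psi_0$ restricts to a character of $\mathfrak i_n$.

\begin{theorem}[\cite{RasW}, Section 2]\label{raskin}
At any level, Whittaker invariants agree with Whittaker coinvariants, so $\Whit_\psi$ commutes with limits and colimits. For $n\geq1$, $!$-averaging is a fully faithful functor $\sC^{I_n,\psi_0}\to\Whit_{\psi_0}(\sC)$. The images increase with $n$ and generate $\Whit_{\psi_0}(\sC)$.
\end{theorem}

\subsection{Levels}

For a root $\alpha$, let $q_\alpha\in\{1,2,\dots,\infty\}$ be the order of $\kappa(\check\alpha,\check\alpha)/2$ in $k/\bZ$. We call $\kappa$ \emph{irrational} if every $q_\alpha$ is infinite.

\begin{definition}\label{large}
The level $\kappa$ has \emph{large denominator} if $\sum m_i/q_{\alpha_i}<1$ for every positive coroot $\sum m_i\check\alpha_i$, where the $\alpha_i$ are the simple roots.
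\end{definition}

Irrational levels have large denominator. Suppose instead that $\fg$ is simple and that $\kappa$ is a rational multiple of the basic form with denominator $q$. Then $q_\alpha=q$ for long roots and $q_\alpha=q/(q,\mathsf r)$ for short roots. For the highest coroot, the sum in the definition is $(\mathsf h-1)/q$ if $(q,\mathsf r)=1$, and it is $\mathsf r({}^L\mathsf h^\vee-1)/q$ if $\mathsf r\mid q$. So the definition reduces to \eqref{e:threshold}. Adding the critical level to $\kappa$ does not change the $q_\alpha$.

\subsection{Genericity theorem}

We can now state our main result.

\begin{theorem}\label{main}
\begin{enumerate}
\item Suppose that $\kappa$ has large denominator, and let $\sC$ be a nonzero $G((t))$-category at level $\kappa$. Then $\Whit_\psi(\sC)\neq0$ for some Whittaker character $\psi$.
\item If in addition $\kappa$ is irrational or the center of $G$ is connected, then $\Whit_\psi(\sC)\neq0$ for every $\psi$.
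\item If $\kappa$ does not have large denominator, then there is a nonzero $G((t))$-category at level $\kappa$ with $\Whit_\psi(\sC)=0$ for every $\psi$.
\end{enumerate}
\end{theorem}

Part (3) is proved in Section \ref{s:sharp}. The other parts follow from three lemmas, in which $G$ is simple and simply connected. Each lemma has its own section below, and only the second depends on the level.

\begin{lemma}\label{descent}
If $\sC\neq0$, then there are a point $x$ and a polar datum $\gamma$ at $x$ with $\gamma\in\Sigma_x$.
\end{lemma}

\begin{lemma}\label{depthzero}
Suppose that $\kappa$ has large denominator and that $\gamma\in\Sigma_x$ for a polar datum $\gamma$ at $x$. Then some strict regular type occurs in $\sC$. If $\kappa$ is irrational, there is a strict regular type $\ty$ such that every class in $G_{\ad}(F)/G(F)$ contains an element $\tau\in G_{\ad}(k[t^{\pm1}])$ for which $\tau\ty$ occurs.
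\end{lemma}

\begin{lemma}\label{ascent}
For each strict regular type $\ty$ there is a Whittaker character $\psi$, depending only on $\ty$, such that $\Whit_\psi(\sC)\neq0$ whenever $\ty$ occurs in $\sC$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{main}(1) and (2)]
Restricting the action to the simply connected cover of the derived group does not change Whittaker models. For a product of groups, the Whittaker model can be taken one factor at a time. So we may assume that $G$ is simple and simply connected, and then (1) is the combination of the three lemmas. For an original group with connected center, (2) is the same statement as (1).

Let $\kappa$ be irrational. Take $\ty$ from Lemma \ref{depthzero} and the corresponding $\psi$ from Lemma \ref{ascent}. The group $G_{\ad}(F)$ acts on $D_\kappa(G((t)))$ by monoidal automorphisms. If $\tau\ty$ occurs in $\sC$, then $\ty$ occurs in the twist of $\sC$ by $\tau$. Hence $\sC$ has nonzero invariants for the $\tau$-conjugate of $(N((t)),\psi)$. As the class of $\tau$ varies, these pairs represent all Whittaker characters up to $G(F)$-conjugacy.
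\end{proof}

\begin{corollary}\label{consequences}
Assume the hypotheses of Theorem \ref{main}(2), and write $\Whit=\Whit_\psi$ for any $\psi$.
\begin{enumerate}
\item Every $G((t))$-category $\sC$ is generated by $\Whit(\sC)$ under the action and colimits.
\item An equivariant functor $\Phi$ is zero, is conservative, or generates its target under colimits if and only if $\Whit(\Phi)$ has the same property.
\item If $\Phi$ has a continuous equivariant right adjoint, then it is fully faithful, or an equivalence, if and only if $\Whit(\Phi)$ is.
\end{enumerate}
\end{corollary}

\begin{proof}
The quotient of $\sC$ by the subcategory in (1) has zero Whittaker model by Theorem \ref{raskin}, so it vanishes. This also shows that $\Whit(\Phi)=0$ implies $\Phi=0$. For the rest of (2), apply Theorem \ref{main} to the kernel and the cokernel of $\Phi$. For (3), apply (2) to the cones of the unit and counit.
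\end{proof}

For example, $\Whit(\widehat\fg_\kappa\modu)$ is the category of modules over the principal W-algebra \cite{RasW}. At these levels, W-algebra modules therefore generate $\widehat\fg_\kappa\modu$ under the loop group.

\section{Descent}\label{s:descent}

\subsection{Optimal points}

We need a relative version of the optimal points of \cite{MP}. Call a polar datum $\gamma$ at $x$ \emph{viable} if $\Sigma_x$ meets $\gamma+\fm_{x,>-r_n}$.

\begin{lemma}\label{optimal}
Let $\gamma$ be viable at $x$, and let $\sA$ be an apartment through $x$. There is a least $s\geq0$ such that $\Sigma_y$ meets $\gamma+\fm_{y,\geq-s}$ for some $y\in\sA$. It is rational and less than $r_n$.
\end{lemma}

\begin{proof}
By viability, some $s_0<r_n$ has this property, and we only consider $s\leq s_0$. The degree of a homogeneous $S$-eigenvector in $\fL$ is a rational affine function on $\sA$. The zero sets of these functions cut $\sA$ into bounded facets. For $\mu\in X_*(S)$, conjugation by $t^\mu$ fixes $\gamma$ and translates $\sA$. Up to these translations there are finitely many facets.

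Suppose that $\gamma+\eta\in\Sigma_y$ with $\eta\in\fm_{y,\geq-s}$. We may discard the part of $\eta$ in $\fm_{y,\geq0}$. Let $a_1,\dots,a_j$ be the degree functions of the remaining components. By Proposition \ref{supports}(4), $\gamma+\eta\in\Sigma_{y'}$ for all $y'$ in the closure of the facet of $y$. So $s$ can be lowered to the minimum of $\max(0,-a_1,\dots,-a_j)$ on this closure, which is attained at a rational point. For a given facet, only finitely many degree functions take a value in $[-s_0,0]$ on it. Hence only finitely many such minima arise.
\end{proof}

\subsection{Proof of Lemma \ref{descent}}

The empty datum is viable by Proposition \ref{supports}(2). Given a viable $\gamma$, take $s$ as in Lemma \ref{optimal}, and rename as $x$ a point where it is attained. If $s=0$, then $\gamma\in\Sigma_x$ and we are done.

Otherwise a strict type $(x,\gamma,s,X)$ occurs. Let $X=X_{\mathrm{ss}}+X_{\mathrm{nil}}$ be the Jordan decomposition, and let $\fm'$ be the centralizer of $X_{\mathrm{ss}}$ in $\fm$. Then $\fm=[X,\fm]+\fm'$. A homogeneous $\mathfrak{sl}_2$-triple in $\fm'$ gives a cocharacter $h$ of $H_x$ that fixes $X_{\mathrm{ss}}$ and has weight $2$ on $X_{\mathrm{nil}}$. We take $h=0$ if $X_{\mathrm{nil}}=0$. After conjugating $X$ by $H_x$, we may assume that $h\in X_*(S)$.

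Put $y=x+\epsilon h\in\sA$. By Lemma \ref{step}, $\Sigma_y$ meets
\[
\gamma+X+\fm'_{x,>-s}\subset\gamma+X_{\mathrm{ss}}+\fm'_{y,>-s}.
\]
If $X_{\mathrm{ss}}=0$, this contradicts the minimality of $s$. So we may append $\gamma_{n+1}=X_{\mathrm{ss}}$, with $r_{n+1}=s$, and the longer datum is viable at $y$.

Some fundamental invariant polynomial is nonzero on each $\gamma_i$. If its degree is $d$, then its value is a multiple of $t^{-dr_i}$, so $dr_i\in\bZ$. Thus the $r_i$ form a decreasing sequence of positive numbers with bounded denominators, and the process stops. \qed

\section{Depth zero}\label{s:zero}

Fix a polar datum $\gamma$ at $x$ with $\gamma\in\Sigma_x$, and an apartment $\sA$ through $x$. After conjugation we may assume that $x\in X_*(T)_\bQ$ and $S\subset T$.

\subsection{Reduction step}

For $z\in\sA$, put
\[
\fj_z=\fm_{z,>0}\oplus\bigoplus_i\fq_{i,z,\geq r_i/2},\qquad
\fj_z^+=\fm_{z,>0}\oplus\bigoplus_i\fq_{i,z,>r_i/2},\qquad
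V_z=\bigoplus_i\fq_{i,z}(r_i/2).
\]
Using $[\fq_i,\fm_i]\subset\fq_i$ and $[\fq_i,\fq_i]\subset\fm_{i-1}$, we see that $[\fj_z,\fj_z]\subset\fj_z^+$. We also have $[\gamma,\fj_z]\subset\bigoplus\fq_{i,z,\geq-r_i/2}$, which is orthogonal to $\fj_z^+$. So the kernel $\fj_z^0$ of $\gamma$ on $\fj_z^+$ is an ideal of $\fj_z$.

The form $\langle\gamma,[-,-]\rangle$ on $V_z$ is the orthogonal sum of the nondegenerate forms $\langle\gamma_i,[-,-]\rangle$. If $n>0$, it follows that $\fj_z/\fj_z^0$ is the Lie algebra of the Heisenberg group $U_z$ of $V_z$. The group $H_z$ preserves all of this structure.

The Kac-Moody cocycle is $(Xt^i,Yt^j)\mapsto i\delta_{i+j,0}\kappa(X,Y)$. Over $\fL_{z,\geq0}$ it is split by changing the standard lift of each $X\in\operatorname{Lie}T$ to $X-\kappa(z,X)\mathbf 1$. We use this splitting to untwist the action of $P_z$. Then $H_z\ltimes U_z$ acts on the invariants of $\exp(\fj_z^0)$ in $\sC$, and Lemma \ref{weil} produces an $H_z$-category $\sE_z$. If $n=0$, we simply take $\sE_z=\sC^{K_{z,0+}}$.

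Let $B_z=SN_z$ be a Borel subgroup of $H_z$, and let $\ell\subset V_z$ be a $B_z$-stable Lagrangian. One exists: take the positive weight spaces for a generic dominant cocharacter, together with a Lagrangian in $V_z^S$. Put
\[
\fp=\fn_z\oplus\ell\oplus\fj_z^+.
\]
Let $\varrho_z$ be half the sum of the weights of $S$ in $\ell$. The weights of $V_z$ are those of $\ell$ and their negatives, so the class of $\varrho_z$ modulo $X^*(S)$ is independent of $\ell$. For $\lambda\in\fs^*$, set
\[
\lambda_z=\lambda-\kappa(z,-)+\varrho_z\in\fs^*/X^*(S).
\]
By Lemma \ref{weil},
\begin{equation}\label{e:borel}
\sC^{\fs\oplus\fp,\,\lambda+\gamma}\simeq\sE_z^{B_z,\lambda_z}.
\end{equation}
On the left, $S$ acts through the standard splitting, which does not depend on $z$.

\begin{lemma}\label{zeroreduction}
Let $(e,h,f)$ be a triple in $\fm_z(0)$ that is principal in $\fm$, with $h\in\fs$. Suppose that $\sE_z^{B_z,\lambda_z}\neq0$ and that $\lambda_z$ is non-integral on every coroot of $H_z$. Then the strict regular type $(z+\epsilon h,\gamma,2\epsilon,f)$ occurs.
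\end{lemma}

\begin{proof}
The triple is also principal in $\fm_z(0)$, since $h$ has even eigenvalues and abelian centralizer. By Lemma \ref{reductive}(2), we may take $B_z$ to be the Borel subgroup defined by $h$. Then $f$ is a nondegenerate character of $\fn_z$, and Lemma \ref{reductive}(3) gives $\sE_z^{N_z,f}\neq0$. By Lemma \ref{weil}, $(\fp,\gamma+f)$ occurs in $\sC$.

Put $y=z+\epsilon h$. By Proposition \ref{supports}(3), it is enough to show that $\fp$ is a polarization of $\gamma+f$ in $\fL_{y,>0}$. Let $Y\in\fL_{y,>0}$ satisfy $[\gamma+f,Y]\perp\fp$. Its component in $\fm$ lies in $\fm_{y,>0}=\fn_z\oplus\fm_{z,>0}\subset\fp$.

Suppose that its component in $\fq_i$ has lowest $z$-degree $d<r_i/2$. Then the $\fq_i$-component of $[\gamma+f,Y]$ has lowest degree $d-r_i$. It therefore pairs nontrivially with $\fq_{i,z}(r_i-d)\subset\fp$, a contradiction. So $Y\in\fp+V_z$, and $Y\in\fp$ because $\ell$ is Lagrangian.
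\end{proof}

\subsection{Crossing walls}

A single monodromy parameter works throughout the apartment.

\begin{lemma}\label{walls}
There is $\lambda\in\fs^*$ such that $\sE_z^{B_z,\lambda_z}\neq0$ for all $z\in\sA$ and all Borel subgroups $B_z\supset S$ of $H_z$.
\end{lemma}

\begin{proof}
Call $y\in\sA$ generic if $S$ acts trivially on $\fm_y(0)$ and on $V_y$. The generic points form the complement of a locally finite arrangement of hyperplanes. The space $V_z^S$ is independent of $z$; fix a Lagrangian $\ell_0$ in it. For generic $y$, let $\Lambda_y$ be the set of $\lambda$ for which
\[
(\fs\oplus\ell_0\oplus\fj_y^+,\ \lambda+\gamma)
\]
occurs in $\sC$. It depends only on the chamber of $y$.

Let $z$ be arbitrary, and let $y$ be a generic point close to $z$. The cocharacter $y-z$ determines a Borel subgroup $B_z$, and every Borel subgroup containing $S$ arises in this way. Let $\ell$ be the sum of $\ell_0$ and the positive weight spaces of $y-z$ in $V_z$. Then $\ell_0\oplus\fj_y^+=\fp$. By \eqref{e:borel},
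\[
\Lambda_y=\{\lambda:\sE_z^{B_z,\lambda_z}\neq0\}.
\]
By Lemma \ref{reductive}(2), this set is the same for all chambers adjacent to $z$. Hence $\Lambda_y$ is independent of $y$.

It remains to see that this set is nonempty. Since $\gamma\in\Sigma_x$, the pair $(\ell\oplus\fj_x^+,\gamma)$ occurs for any Lagrangian $\ell\subset V_x$. So $\sE_x\neq0$, and Lemma \ref{reductive}(1) applies.
\end{proof}

\subsection{Special points}\label{ss:special}

Write $\theta=\theta_x$. We use the following facts on automorphisms of finite order \cite{St}. The centralizer $T_M$ of $S$ in $M$ is a maximal torus, and it lies in a $\theta$-stable Borel subgroup of $M$. The torus $S$ is the identity component of $T_M^\theta$. If we choose one simple root of $M$ in each $\theta$-orbit $O$, their restrictions $a_O$ to $S$ are linearly independent.

The automorphism $\theta_z^{|O|}$ acts on the root spaces in $O$ by a root of unity. Moving $z$ by $\mu$ multiplies it by $\zeta^{|O|a_O(\mu)}$. We can therefore choose $z_0\in\sA$ at which all these scalars are $1$. Then $\theta_{z_0}$ preserves a pinning of $M$.

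It follows that $\fl=\fm_{z_0}(0)$ contains a principal triple $(e,h,f)$ of $\fm$, where $h\in\fs$ is the sum of the positive coroots of $M$. The simple roots of $\fl$ are the $a_O$, and its simple coroots are
\begin{equation}\label{e:coroots}
a_O^\vee=n_O\sum_{\alpha\in O}\check\alpha.
\end{equation}
Here $n_O=2$ if $O$ contains two adjacent roots, and $n_O=1$ otherwise.

We next construct translates of $z_0$. Let $Q^\vee=X_*(T_M)$ and $P^\vee=X_*(T_M/Z(G))$ be the coroot and coweight lattices of $G$. Choose $m>0$ with $mx\in X_*(T)$. For $\nu\in P^\vee$, put
\[
\tau_\nu=t^{-x}\Bigl(\prod_{j=0}^{m-1}(\theta^j\nu)(\zeta^{-j/m}t^{1/m})\Bigr)t^x.
\]
This is invariant under $t^{1/m}\mapsto\zeta^{1/m}t^{1/m}$, so it lies in $G_{\ad}(k[t^{\pm1}])$. It is the norm of $\nu(t^{1/m})$ in the $F$-torus $t^{-x}(T_M/Z(G))t^x$. The Kottwitz homomorphism is functorial and compatible with norms \cite[Section 7]{Kot}, \cite[Section 2]{PR}. So the class of $\tau_\nu$ in $G_{\ad}(F)/G(F)\simeq P^\vee/Q^\vee$ is that of $\nu$.

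The product in parentheses is $t^{\bar\nu}$ times a constant element of $T_M/Z(G)$, where $\bar\nu\in X_*(S)_\bQ$ is the average of the $\theta^j\nu$. Hence $\tau_\nu$ fixes $S$ and the $\gamma_i$, and it carries $z_0$ to $z=z_0-\bar\nu$. It identifies $H_{z_0}$ with $H_z$ and $V_{z_0}$ with $V_z$, compatibly with $S$. In particular, the two groups have the same coroots, and $\varrho_z\equiv\varrho_{z_0}$. Since $\kappa$ is $\theta$-invariant, we obtain
\begin{equation}\label{e:shift}
\lambda_z=\lambda_{z_0}+\kappa(\nu,-)|_\fs.
\end{equation}

\subsection{Non-integrality}

The following lemma is the only place where the denominator is used.

\begin{lemma}\label{nonintegral}
Suppose that $\kappa$ has large denominator. For every $\chi\in\fs^*$ there is $\nu\in P^\vee$ such that $\chi+\kappa(\nu,-)$ is non-integral on all coroots of $\fl$. If $\kappa$ is irrational, $\nu$ can be chosen in any class modulo $Q^\vee$.
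\end{lemma}

\begin{proof}
First let $\kappa$ be irrational. Then $\kappa(h,a^\vee)$ is irrational for each coroot $a^\vee$ of $\fl$. For any $\nu_0$, all but finitely many of the elements $\nu_0+jh$ with $j\in\bZ$ have the required property, and $h\in Q^\vee$.

Now let $\kappa$ be rational. We restrict all functionals to the span of the coroots of $\fl$. Let $\Gamma$ be the group generated by the fundamental weights $\varpi_O$ of $\fl$ and by the $\kappa(\nu,-)$ for $\nu\in P^\vee$. It is stable under the Weyl group $W$ of $\fl$, because $W$ acts on $P^\vee$ preserving $\kappa$.

We have $\kappa(\nu,\check\alpha)=\alpha(\nu)\kappa(\check\alpha,\check\alpha)/2$. The simple roots of $M$ are part of a system of simple roots of $G$, so their values on $\nu$ can be prescribed arbitrarily. By \eqref{e:coroots},
\[
\Gamma=\bigoplus_O\bZ\,\varpi_O/q_O,\qquad q_O=q_\alpha/(q_\alpha,n_O)\quad(\alpha\in O).
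\]
It is enough to find an element of $W(\chi+\Gamma)$ that is non-integral on all coroots. We can do this for each simple factor of $\fl$ separately, so assume that $\fl$ is simple. Let $a^\vee=\sum m_Oa_O^\vee$ be its highest coroot. We claim that
\begin{equation}\label{e:height}
\sum_O m_O/q_O<1.
\end{equation}

The algebra $\fl$ is the fixed subalgebra of a pinned automorphism of a simple factor $\fm^1$ of $\overline\fm$. If that automorphism is trivial, \eqref{e:height} is a case of Definition \ref{large}. Otherwise $\fm^1$ is simply laced. Its roots then have a common value $q'$ of $q_\alpha$, and Definition \ref{large} gives $\mathsf h(\fm^1)-1<q'$.

For the foldings $A_{2j-1}\to C_j$, $D_{j+1}\to B_j$, $E_6\to F_4$ and $D_4\to G_2$, the Coxeter number is unchanged and every $q_O$ equals $q'$. So \eqref{e:height} holds. For $A_{2j}\to B_j$, the $m_O$ are $2,\dots,2,1$. Only the last orbit has $n_O=2$, and there $q_O\geq q'/2$. So the sum is at most $2j/q'<1$. This proves the claim.

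Applying a $\bQ$-linear retraction $k\to\bQ$, we may assume that $\chi$ is rational. Replace $\chi$ by a dominant element of $W(\chi+\Gamma)$ of minimal length. For each $O$, the element $a_O/q_O$ is the difference between $\varpi_O/q_O$ and its simple reflection, so it lies in $\Gamma$. The root $a$ is conjugate to some $a_O$; put $q_a=q_O$. Then $a/q_a\in\Gamma$ and $a^\vee(\Gamma)=q_a^{-1}\bZ$. Comparing the lengths of $\chi$ and $\chi-a/q_a$ gives $a^\vee(\chi)\leq1/q_a$.

If $\chi=0$, put $\chi'=\sum_O\varpi_O/q_O$. Otherwise choose $O'$ with $a_{O'}^\vee(\chi)>0$, and put
\[
\chi'=\chi+\sum_{O\neq O'}\varpi_O/q_O.
\]
In both cases $\chi'$ is positive on the simple coroots. In the second case, $m_{O'}/q_{O'}$ is a positive element of $a^\vee(\Gamma)$, so it is at least $1/q_a\geq a^\vee(\chi)$. Thus in both cases $a^\vee(\chi')\leq\sum m_O/q_O<1$. So $\chi'$ takes values strictly between $0$ and $1$ on all positive coroots.
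\end{proof}

\subsection{Proof of Lemma \ref{depthzero}}

Take $\lambda$ from Lemma \ref{walls}, take $z_0$ and $(e,h,f)$ from Section \ref{ss:special}, and put $\ty=(z_0+\epsilon h,\gamma,2\epsilon,f)$. Apply Lemma \ref{nonintegral} to $\lambda_{z_0}$ to obtain $\nu$. By \eqref{e:shift}, Lemma \ref{zeroreduction} applies at $z=\tau_\nu z_0$ to the triple $\tau_\nu(e,h,f)$. It shows that $\tau_\nu\ty$ occurs. If $\kappa$ is irrational, the class of $\tau_\nu$ can be prescribed. \qed

\section{Ascent}\label{s:ascent}

We write $\ty\Rightarrow\ty'$ if $\ty'$ occurs in every $G((t))$-category in which $\ty$ occurs.

\subsection{Moving a type}

Lemma \ref{step} only allows a small displacement. Under a condition on weights, it can be iterated.

\begin{lemma}\label{move}
Let $(x,\gamma,s,X)$ be a strict type, let $\mu$ be a rational cocharacter of $H_x$, and let $w\in\bQ$. Suppose that $[\mu,X]=wX$, that $0<s-w\leq r_n$, and that all weights of $\mu$ on $\fm/[X,\fm]$ are at least $w$. Then
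\[
(x,\gamma,s,X)\Rightarrow(x+\mu,\gamma,s-w,X).
\]
\end{lemma}

\begin{proof}
For rational $u\in[0,1]$, put $x_u=x+u\mu$ and $s_u=s-uw$. Then $(x_u,\gamma,s_u,X)$ is a type, and it is strict for $u<1$. Choose a graded $\mu$-stable complement $\fc$ to $[X,\fm]$ in $\fm$. The condition on weights gives
\[
\fc_{x_u,>-s_u}\subset\fc_{x_v,>-s_v}\qquad(u\leq v).
\]

Divide $[0,1]$ into finitely many intervals on whose interiors $\fL_{x_u,>0}$ is constant. Let $[u,v]$ be one of them, and suppose that the type at $u$ occurs. By Lemma \ref{step}, $\Sigma_{x_{u+\epsilon}}$ meets $\gamma+X+\fc_{x_u,>-s_u}$. By Proposition \ref{supports}(4), $\Sigma_{x_{u+\epsilon}}\subset\Sigma_{x_v}$. So the type at $v$ occurs.
\end{proof}

\subsection{Kostant slices}

A homogeneous regular element need not lie in a homogeneous Kostant slice. We show that it does after a change of point. See \cite{Pan} for Kostant slices in periodic gradings.

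\begin{lemma}\label{kostant}
Let $X\in\fm_x(-s)$ be regular in $\fm$. There are a rational cocharacter $\mu$ of $H_x$ centralizing $X$, and a principal triple $(e,h,f)$ in $\fm$ of degrees $(s,0,-s)$ at $x+\mu$, such that $X\in f+\fm^e$.
\end{lemma}

\begin{proof}
We evaluate at $t=1$ and work in $\overline\fm$, with $\theta=\theta_x$. We use three results of Kostant \cite{Kos}. The group $M_{\ad}$ acts simply transitively on principal triples. A slice $f+\overline\fm^e$ meets each regular orbit exactly once. The centralizer $J\subset M_{\ad}$ of the regular element $X$ is connected and commutative.

Choose a principal triple with $X\in f+\overline\fm^e$. Let $\theta_0\in M_{\ad}\theta$ be the automorphism of $\overline\fm$ that takes $(e,h,f)$ to $(\zeta^se,h,\zeta^{-s}f)$. It has finite order, and $\zeta^s\theta_0$ preserves the slice. The element $\zeta^s\theta_0X$ is conjugate to $\zeta^s\theta X=X$, so it equals $X$. Hence $\theta=j\theta_0$ with $j\in J$, and $\theta$ and $\theta_0$ act in the same way on $J$.

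Choose $m$ with $\theta^m=\theta_0^m=1$. Then $j\,\theta(j)\cdots\theta^{m-1}(j)=1$. Since $J$ is connected and commutative, we can write $j=j_0\,j_1\,\theta(j_1)^{-1}$, with $j_1\in J$ and $j_0$ in the identity component of $J^\theta$. It follows that $j_0^m=1$. So $j_0=\zeta^{-\mu}$ for a rational cocharacter $\mu$ of $J^\theta$, which lifts to a rational cocharacter of $H_x$.

On $\overline\fm$ we now have $\theta_{x+\mu}=\zeta^\mu\theta=j_1\theta_0j_1^{-1}$. The $j_1$-conjugate of our triple therefore lifts to a triple in $\fm$ of the required degrees. Its slice contains $j_1X=X$.
\end{proof}

\subsection{Proof of Lemma \ref{ascent}}

Let $\ty=(x,\gamma,s,X)$ be strict and regular. We argue by induction on the length $n$ of $\gamma$. None of the choices below depends on $\sC$.

\subsubsection{Passing to a nilpotent element}

Take $\mu$ and $(e,h,f)$ from Lemma \ref{kostant}. The space $\fm/[X,\fm]$ is dual to the centralizer of $X$, which is abelian and contains $\mu$. So $\mu$ acts on it with weight zero. By Lemma \ref{move}, we may replace $x$ by $x+\mu$.

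The weights of $h$ on $\fm^e$ are nonnegative, while $f$ has weight $-2$. Hence
\[
X+\fm_{x,>-s}\subset f+\fm_{x+\epsilon h,>-s-2\epsilon}.
\]
Lemma \ref{step}, with $\fc=\fm$, gives $\ty\Rightarrow(x+\epsilon h,\gamma,s+2\epsilon,f)$. So we may assume that $X=f$.

Since $\fm/[f,\fm]\simeq\fm^e$, Lemma \ref{move} now gives
\begin{equation}\label{e:grow}
(x,\gamma,s,f)\Rightarrow(x+uh,\gamma,s+2u,f)\qquad(u\geq0,\ s+2u\leq r_n).
\end{equation}

\subsubsection{The inductive step}

Suppose that $n>0$. By \eqref{e:grow}, we can increase $s$ to $r_n$, arriving at a point $y$. Directly from the definitions,
\[
(y,\gamma,r_n,f)\Rightarrow\bigl(y,(\gamma_1,\dots,\gamma_{n-1}),r_n,\gamma_n+f\bigr).
\]
The new type is strict. It is regular because $f$ is regular nilpotent in the centralizer of $\gamma_n$ in $\fm_{n-1}$. So the inductive hypothesis applies.

\subsubsection{The base case}

Suppose that $n=0$, so that $\fm=\fL$. After conjugating by $G(k[t^{\pm1}])$, we may assume that $x\in X_*(T)_\bQ$ and $h=2\check\rho$. Then $f$ is a sum of negative Chevalley generators with nonzero monomial coefficients. Twisting by an element of $T_{\ad}(k[t^{\pm1}])$ only changes the Whittaker character, so we may assume that $f=tf_\circ$. This forces $x=(s+1)\check\rho$. By \eqref{e:grow}, we may assume that $m=s+1$ is an integer.

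We then have
\[
\mathfrak i_m=\fn((t))_{x,\geq0}+\fL_{x,\geq m}\subset\fL_{x+\epsilon h,>0}.
\]
Suppose that the type occurs. Lemma \ref{step}, with $\fc=\fL^e\subset\fn((t))$, gives an element $f+Y\in\Sigma_{x+\epsilon h}$ with $Y\in\fn((t))_{x,>1-m}$. Such a $Y$ is orthogonal to both summands of $\mathfrak i_m$. So $f+Y$ restricts to the character $\psi_0$ of $\mathfrak i_m$, and $(\mathfrak i_m,\psi_0)$ occurs by the definition of the support. Theorem \ref{raskin} gives $\Whit_{\psi_0}(\sC)\neq0$. \qed

\section{Sharpness}\label{s:sharp}

Here $G$ is reductive, and $\kappa$ fails to have large denominator on a simple factor $\fg_1$. So $\kappa|_{\fg_1}$ is a rational multiple $c$ of the basic form, and the denominator $q$ of $c$ violates \eqref{e:threshold}.

\subsection{Admissible modules}

The Killing form of $\fg_1$ is an integral level for $G$. Adding a multiple of it to $\kappa$ changes neither the 2-category of $G((t))$-categories nor the functors $\Whit_\psi$. We may therefore assume that $c=-\mathsf h^\vee+p/q$ with $(p,q)=1$ and $p\geq\mathsf h$. Then $c$ is an admissible level.

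Let $\mathcal I$ be the maximal ideal of the affine vertex algebra $V^c(\fg_1)$. Let $\mathcal X\subset\fg_1^*\simeq\fg_1$ be the associated variety of the simple quotient. This is the zero locus of the image of $\mathcal I$ in the $C_2$-algebra $\Sym\fg_1$. Arakawa \cite{Ar} proved that $\mathcal X$ is the closure of a nilpotent orbit, and that this orbit is regular exactly when \eqref{e:threshold} holds. So in our case $\mathcal X$ contains no regular element.

Let $\sN$ be the abelian category of smooth $\widehat\fg_\kappa$-modules on which the fields of all elements of $\mathcal I$ vanish. It is closed under subquotients. It is also stable under twisting by $G_{\ad}(F)$. Indeed, a loop $g$ transforms the field of $u$ at $z$ by applying to $u$ the Taylor expansion of $g$ at $z$ (see \cite[Chapter 7]{FBZ}), and $G_{\ad}[[t]]$ preserves $\mathcal I$. The same holds after any extension of $k$.

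\begin{lemma}\label{noeigen}
For $n\geq2$, no object of $\sN$ contains a nonzero $(\mathfrak i_n,\psi_0)$-eigenvector.
\end{lemma}

\begin{proof}
After twisting by $t^{n\check\rho}$, such a vector $v$ is killed by $t^n\fg[[t]]$, and $Xt^{n-1}$ acts on it by $\langle f_\circ,X\rangle$ for $X\in\fn$. The operators $Xt^{n-1}$ with $X\in\fg_1$ commute on the invariants of $t^n\fg[[t]]$. They make this space a $\Sym\fg_1$-module. In it, $v$ is supported on the $\fg_1$-component of $f_\circ+\operatorname{Lie}B$, which consists of regular elements.

Consider a monomial of conformal weight $d$ with $j$ factors in $V^c(\fg_1)$. By normal ordering, its field applied to $v$ has a pole of order at most $d+j(n-1)$. This is less than $nd$ unless $j=d$. When $j=d$, the coefficient of $z^{-nd}$ is given by the action of the corresponding monomial in $\Sym^d\fg_1$. So the image of $\mathcal I$ in $\Sym\fg_1$ kills $v$, and $v$ is also supported on $\mathcal X$. Hence $v=0$.
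\end{proof}

\subsection{Proof of Theorem \ref{main}(3)}

Let $\mathbb L\in\sN$ be the tensor product of $V^c(\fg_1)/\mathcal I$ with the vacuum module for the complementary ideal of $\fg$. It is $G[[t]]$-equivariant. Let $\sC\subset\widehat\fg_\kappa\modu$ be the $G((t))$-subcategory that it generates. Then $\sC\neq0$.

Twisted D-modules on the affine Grassmannian are generated under colimits by delta modules at field-valued points. So $\sC$ is generated by the restrictions of scalars of the translates $\mathbb M=g\mathbb L_{k'}$, where $k'/k$ is a field extension and $g\in G(k'((t)))$. By Theorem \ref{raskin}, it suffices to show that $\delta_{I_n,\psi_0}\star\mathbb M=0$ for $n\geq2$. Other Whittaker characters are handled by further twisting $\mathbb M$ by $T_{\ad}(F)$.

The module $\mathbb M$ is equivariant for an open normal subgroup $K\subset I_n$ on which $\psi_0$ is trivial. The convolution is then computed by the de Rham complex of $I_n/K$, with coefficients in the family of twists of $\mathbb M$ tensored with the character sheaf. This is a bounded complex with terms in $\sN$. Its cohomology modules lie in $\sN$ and are $(I_n,\psi_0)$-equivariant. Since $I_n$ is prounipotent, a nonzero equivariant module contains an eigenvector. So the cohomology vanishes by Lemma \ref{noeigen}, and the convolution is zero. \qed

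\appendix

\section{Actions of groups of finite type}

We collect the finite dimensional facts used above. They are categorical forms of classical arguments. The convention on fields from Section \ref{ss:notation} is in force.

\subsection{Commutative groups}

\begin{lemma}\label{fibers}
Let $A$ be a vector group or a torus acting on a nonzero category $\sE$. Then $\sE^{A,\lambda}\neq0$ for some $\lambda\in\mathfrak a^*$.
\end{lemma}

\begin{proof}
Work over a field of definition $k_1$ of finite transcendence degree over $k_0$. The sheaf of differential operators generates $D(A)$. It is flat over $\Sym\mathfrak a$, and its fiber at a scheme-theoretic point $\lambda$ of $\mathfrak a^*$ is the corresponding character sheaf over $k_1(\lambda)$. The residue fields generate $\operatorname{QCoh}(\mathfrak a^*)$ under colimits and shifts, so these character sheaves generate $D(A)$. Hence one of them acts nontrivially on $\sE$. Now embed $k_1(\lambda)$ in $k$ over $k_1$.
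\end{proof}

\subsection{Unipotent groups}

\begin{lemma}\label{kirillov}
Let a unipotent group $U$ act on $\sE$, and suppose that $(\fk,\psi)$ occurs, where $\fk\subset\fu$. Then $\psi$ extends to a functional $\xi\in\fu^*$ such that $(\fh,\xi)$ occurs for every subalgebra $\fh$ subordinate to $\xi$.
\end{lemma}

\begin{proof}
Occurrence passes to subalgebras and is preserved by conjugation. We also have the following extension property. Suppose that $(\fh_0,\phi)$ occurs, that $\fh_0$ has codimension one in a subalgebra $\fh$, and that $\phi$ kills $[\fh,\fh]$. Then some extension of $\phi$ to $\fh$ occurs. To see this, twist by one extension and apply Lemma \ref{fibers} to the resulting action of $\mathbb G_a$ on $\sE^{\fh_0,\phi}$.

We use induction on $\dim U$. By the extension property, we may assume that $\fk$ contains the center $\fz$ of $\fu$. It is also enough to test those $\fh$ that contain $\fz$. If $\psi|_\fz$ has a nonzero kernel, pass to its invariants and to the quotient group. So assume that $\dim\fz=1$ and $\psi|_\fz\neq0$. The case $\fu=\fz$ is trivial.

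Otherwise, choose $Y\notin\fz$ with $[\fu,Y]\subset\fz$. Its centralizer $\fu_0$ is an ideal of codimension one. Apply the inductive hypothesis to $\fu_0$ and $(\fk\cap\fu_0,\psi)$, and extend the resulting functional to some $\xi\in\fu^*$ that agrees with $\psi$ on $\fk$.

Let $\fh\supset\fz$ be subordinate to $\xi$, and put $\fh_0=\fh\cap\fu_0$. Then $(\fh_0,\xi)$ occurs. If $\fh\neq\fh_0$, some extension of $\xi|_{\fh_0}$ to $\fh$ occurs. The group $\exp(kY)$ normalizes $\fh$ and centralizes $\fh_0$. It permutes these extensions transitively, because $\xi|_\fz\neq0$. So $(\fh,\xi)$ occurs.
\end{proof}

\subsection{Reductive groups}

\begin{lemma}\label{reductive}
Let a connected reductive group $H$ act on $\sE$, and let $B_H=SN_H$ be a Borel subgroup.
\begin{enumerate}
\item If $\sE\neq0$, then $\sE^{B_H,\lambda}\neq0$ for some $\lambda\in\fs^*$.
\item For fixed $\lambda$, the vanishing of $\sE^{B_H,\lambda}$ is independent of the choice of $B_H\supset S$.
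\item If $\sE^{B_H,\lambda}\neq0$ and $\lambda$ is non-integral on every coroot, then $\sE^{N_H,\psi}\neq0$ for every nondegenerate character $\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \cite[Corollary 2.9]{RY}, $\sE$ is generated by $\sE^{N_H}$ under the action. So (1) follows from Lemma \ref{fibers}.

Let $P\supset B_H$ be a parabolic subgroup such that $\lambda$ is non-integral on all coroots of its Levi factor. The category of $N_H$-equivariant $\lambda$-twisted D-modules on $P/B_H$ is then the direct sum of copies of $\operatorname{Vect}$ indexed by the Bruhat cells. Under \cite{BB}, this is the semisimplicity of category $\mathcal O$ at a weight with no integral coroots.

Let $U$ be the maximal unipotent subgroup of the Levi factor opposite to $B_H$, and let $\psi$ be any character of $U$. The convolution
\[
\sK=\delta_{N_H,0}\star\delta_{U,\psi}\star\delta_{B_H,\lambda}
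\]
is an object of the above category. The product of the last two factors has rank one on the open cell $UB_H/B_H$. This cell contains the base point, which is fixed by $N_H$. By base change, the $!$-fiber of $\sK$ at the base point is one dimensional. So a shift of $\delta_{B_H,\lambda}$ is a direct summand of $\sK$. Thus if $\sE^{B_H,\lambda}\neq0$, then $\delta_{U,\psi}\star\delta_{B_H,\lambda}$ acts nontrivially on $\sE$.

Taking $P=H$ proves (3), since all maximal unipotent subgroups with nondegenerate characters are conjugate. For (2), it is enough to pass from $B_H$ to the Borel subgroup $B_H'$ adjacent to it across a simple root $a$. If $\lambda(a^\vee)\notin\bZ$, take $P$ to be the corresponding minimal parabolic and $\psi=0$. Then $\delta_{U,0}\star\delta_{B_H,\lambda}$ is left $(B_H',\lambda)$-equivariant. If $\lambda(a^\vee)\in\bZ$, the reflection in $a$ fixes $\lambda$ modulo $X^*(S)$, and we conjugate by a lift of it.
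\end{proof}

\subsection{Heisenberg groups}

Let $V$ be a symplectic representation of a connected reductive group $H$. Let $U=V\times\mathbb G_a$ be its Heisenberg group, and fix a nonzero character $\gamma$ of the center. For a Lagrangian $\ell\subset V$ and a $U$-category $\sE$, write $\sE^\ell$ for the invariants of $\ell\times\mathbb G_a$ against $(0,\gamma)$.

\begin{lemma}\label{weil}
For every $H\ltimes U$-category $\sE$ there is an $H$-category $\sE'$ with the following property. If a connected subgroup $Q\subset H$ preserves a Lagrangian $\ell$, then $\sE'$ is equivalent as a $Q$-category to the twist of $\sE^\ell$ by the character $\frac12\operatorname{tr}(-|\ell)$ of $\operatorname{Lie}Q$.
\end{lemma}

The sign of this character does not matter, since twice it integrates to a character of $Q$.

\begin{proof}
Let $A$ be the Weyl algebra obtained from the enveloping algebra of $\fu$ by fixing the central character $\gamma$. The action of $H\ltimes U$ on $A$ has an equivariant quantum moment map, given on $\fh$ by $\fh\to\mathfrak{sp}(V)\simeq\Sym^2V\subset A$. So $H\ltimes U$ acts strongly on $A\modu$. Define
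\[
\sE'=\operatorname{Hom}_U(A\modu,\sE).
\]
It is acted on by $(H\ltimes U)/U=H$.

The group $Q\ltimes U$ acts transitively on the affine space $V/\ell$, with stabilizer $Q\ltimes(\ell\times\mathbb G_a)$. In the Schr\"odinger model, $A$ is the ring of differential operators on $V/\ell$, and $\operatorname{Lie}Q$ acts through half-densities. In other words, $A$, together with its moment map, is the ring of twisted differential operators attached to the character $(\pm\frac12\operatorname{tr}(-|\ell),0,\gamma)$ of the Lie algebra of the stabilizer. Hence $A\modu$ is induced from that character as a $Q\ltimes U$-category. The lemma follows by Frobenius reciprocity.
\end{proof}

\end{document}
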